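\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sol}{\mathrm{sol}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\begin{abstract}
The inverse problem for class field towers asks which finite solvable groups are the Galois group of the Hilbert class field tower of a global field of given unit rank. We solve this problem for function fields of unit rank at least $100$, in the absence of roots of unity of order dividing the order of the group. The groups that occur are exactly those to which the non-abelian Cohen--Lenstra measure, with moments $|G|^{-u}$, gives positive probability. The result concerns the whole tower, at all primes at once and including the characteristic, whereas the method of moments sees finitely many primes at a time. In particular, Hilbert class field towers of every finite length occur in genus $4$ and unit rank $8$.
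\end{abstract}

\title{The finite Hilbert class field towers of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Hilbert class field tower of a global field is obtained by passing repeatedly to the Hilbert class field. It stops exactly when it reaches a field of class number one, and its Galois group is then a finite solvable group. Shafarevich \cite{Sha} found that the unit rank limits the number of relations of such groups, and Golod and Shafarevich \cite{GS} deduced that some towers are infinite. The inverse problem asks whether there is any other restriction.

The non-abelian Cohen--Lenstra heuristics suggest an answer. For each $u\geq 1$ there is a unique measure $\mu_u$ on profinite groups for which the average number of surjections to each finite group $G$ is $|G|^{-u}$. It was constructed by Liu and Wood \cite{LW}, and Sawin and Wood \cite{SW} recovered it from these moments. It is the basic model for the Galois group of the maximal unramified extension of a field of unit rank $u$, when there are no symmetries and no roots of unity. One therefore expects a finite solvable group to be the group of a tower exactly when it is, with positive probability, the prosolvable completion of a $\mu_u$-random group.

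The goal of this paper is to prove this for function fields when $u\geq100$.

\subsection{Main result}

Let $K$ be a global function field with constant field $\F_q$, and let $S$ be a nonempty finite set of places of $K$, thought of as the infinite places. The units of the ring of $S$-integers have rank $u=|S|-1$, which we call the \emph{unit rank} of $(K,S)$. Following Rosen \cite{Ros}, the Hilbert class field of $(K,S)$ is the maximal abelian unramified extension in which every place of $S$ splits completely. Its Galois group is the class group of the $S$-integers. Iterating, with the places above $S$, gives the \emph{Hilbert class field tower}. We write $T(K,S)$ for the Galois group of the union of the tower over $K$.

We say that $(K,S)$ is \emph{clean for} a finite group $G$ if the degrees of the places in $S$ have greatest common divisor $1$ and $\gcd(q-1,|G|)=1$. The first condition keeps the constant field from growing in the tower. The second then says that the tower has no nontrivial root of unity of order dividing $|G|$.

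For a prime $\ell$ and a finite $\F_\ell[G]$-module $V$, let $h^i(G,V)=\dim_{\F_\ell}H^i(G,V)$. We define
\[
\chi(G,V)=h^0(G,V)-h^1(G,V)+h^2(G,V),\qquad
\delta(G)=\max_V\left\lceil\frac{\chi(G,V)}{\dim V}\right\rceil-1,
\]
where the maximum is over all primes $\ell$ and all simple $V$. The number $\delta(G)$ is the least excess of relations over generators in a profinite presentation of $G$ \cite{Lub}, though we will only use the definition.

\begin{theorem}\label{T:main}
Let $u\geq 100$ and let $G$ be a finite solvable group. The following are equivalent.
\begin{enumerate}
\item We have $T(K,S)\simeq G$ for some $(K,S)$ of unit rank $u$ that is clean for $G$.
\item We have $\delta(G)\leq u$.
\item The prosolvable completion of a $\mu_u$-random group is isomorphic to $G$ with positive probability.
\end{enumerate}
\end{theorem}

This follows from a more precise statement, which applies to groups that need not be solvable. For an extension $L/K$, the \emph{class number} of $L$ means that of its ring of $S$-integers.

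\begin{theorem}\label{T:general}
Let $G$ be a finite group and $u$ a non-negative integer.
\begin{enumerate}
\item[(Non-existence):] Let $(K,S)$ have unit rank $u$, and let $L/K$ be an unramified $G$-extension, split completely at $S$, such that $L$ has class number one. Then $\delta(G)\leq u+1$. If $(K,S)$ is clean for $G$, then $\delta(G)\leq u$.
\item[(Existence):] Suppose that $G$ is generated by $d\geq1$ elements and that $u\geq\max(\delta(G),4d)$. Fix a prime $p$. For every sufficiently large power $q$ of $p$ with $\gcd(q-1,|G|)=1$, there are a function field $K$ of genus $2d$ with constant field $\F_q$ and an unramified $G$-extension $L/K$ with the following property. For every $n$ there is a set $S$ of $u+1$ places of $K$, split completely in $L$, such that $(K,S)$ is clean for $G$, the field $L$ has class number one, and $L$ has no nontrivial unramified Galois extension of degree at most $n$ split completely above $S$.
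\end{enumerate}
\end{theorem}

Suitable $q$ exist for every $G$: take $q=2^m$ with $m$ a large prime. When $|G|$ is even, the characteristic is forced to be $2$, so it matters that $p$ is allowed to divide $|G|$.

For solvable groups, the hypothesis on generators is removed by the following inequality.

\begin{proposition}\label{P:GS}
A finite solvable group $G$ with $\delta(G)\leq u$ can be generated by fewer than $5+2\sqrt{u+3}$ elements.
\end{proposition}

\begin{corollary}\label{C:length}
For every $n\geq1$ there is a pair $(K,S)$ of genus $4$ and unit rank $8$ whose Hilbert class field tower has length exactly $n$.
\end{corollary}

\begin{remark}
Our results fall short of the heuristics in several ways. We determine which groups occur, but not how often, and we prove nothing about number fields. The constant field depends on $G$, and the places of $S$ may have large degree. For $u<100$ the equivalence is proved only for groups with at most $u/4$ generators. For non-solvable $G$ we do not exclude extensions of $L$ with very large non-abelian simple Galois group.
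\end{remark}

\subsection{Motivation from number theory and prior work}

Ozaki \cite{Oza} proved that every finite $\ell$-group is the Galois group of the $\ell$-class field tower of some number field. Hajir, Maire, and Ramakrishna \cite{HMR} and Kim \cite{Kim} have given quantitative versions. These theorems control one prime, and they allow the unit rank to be much larger than Shafarevich's bound requires. For the whole tower of a number field, even the existence of finite towers of unbounded length is open, since it would give infinitely many number fields of class number one.

Over function fields, Liu, Wood, and Zureick-Brown \cite{LWZB} computed the moments of unramified Galois groups of random $\Gamma$-extensions of $\F_q(t)$ as $q\to\infty$. Sawin and Wood \cite{SW2} used their solution of the moment problem \cite{SW} to find the distribution, including the effect of roots of unity, and obtained existence and non-existence theorems from it. Those results describe the maximal quotient in a fixed level, so they involve finitely many primes, none of which divides $q|\Gamma|$. Convergence of moments alone cannot show that a tower stops: multiplying a random group by $\Z/\ell$, with $\ell\to\infty$, changes none of its limiting moments \cite[Example 6.14]{WW}. See \cite{BL} and \cite[Section 3]{Ell} for discussions of the heuristics at infinitely many primes.

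If the size of $S$ is unrestricted, it is easy to make a tower stop at a chosen unramified extension, by adding split places to $S$ until the class group is killed. The content of Theorem~\ref{T:main} is that one needs no more places than cohomology demands.

Several of our ingredients have earlier sources. The (Non-existence) part is Shafarevich's argument with twisted coefficients, as in the work of Shusterman \cite{Shu} and Liu \cite{Liu}, and we include it for completeness. Deforming covers of curves with rational components is a standard source of \'etale covers of degree divisible by the characteristic \cite{Ste}. Nielsen moves on such curves appear in the theory of Schottky space \cite{GH}. Proposition~\ref{P:GS} is a version of the Golod--Shafarevich inequality with coefficients. Using a group action to sharpen that inequality goes back to Koch and Venkov \cite{KV}.

\subsection{Strategy of proof}

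Let $Y\to X$ be the cover of curves corresponding to $L/K$. By the Chebotarev density theorem, we can make $L$ have class number one as soon as $\Pic(Y)/\ell$ is generated by $u+1$ elements as a $G$-module for every prime $\ell$.

At a prime dividing $|G|$ there may be no room to spare, so Frobenius must be prescribed with some precision. We show that the action of any automorphism of a free group of rank $g$ on a finite quotient can be imitated by Frobenius on a curve of genus $g$. We choose an automorphism of a free group of rank $2d$ that imposes $d$ of the relations of $G$. It governs half of the cohomology of $Y$. Poincar\'e duality governs the other half, and we adjust the relations so that this half has no fixed vectors.

At the infinitely many remaining primes we have no control of Frobenius. However, $2g+1$ generators always suffice there. It is therefore essential that the genus of $X$ depends only on the number of generators of $G$, and not on its order. Finally, Proposition~\ref{P:GS} shows that for solvable $G$ the genus we use is $O(\sqrt u)$.

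\subsection{Organization of the paper}

Section~\ref{S:prelim} collects facts on generators of modules and groups. In Section~\ref{S:GS} we prove Proposition~\ref{P:GS}, and in Section~\ref{S:curves} we construct curves with prescribed Frobenius action. Section~\ref{S:main} contains the proofs of Theorems~\ref{T:general} and~\ref{T:main}. Section~\ref{S:examples} gives examples, including Corollary~\ref{C:length}.

\subsection{Further notation and conventions}

Dimensions of $\F_\ell[G]$-modules, and their tensor products, are taken over $\F_\ell$. We write $M/h$ for $M/hM$. Homomorphisms from profinite groups are continuous. Unless it is called stable, a curve over $\F_q$ is smooth, projective, and geometrically connected, and $\overline X$ denotes the base change of $X$ to $\overline{\F}_q$. We use Grothendieck's theorem that $\pi_1(\overline X)$ is topologically generated by $2g$ elements when $X$ has genus $g$.

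\section{Preliminaries on generators and relations}\label{S:prelim}

Throughout this section $G$ is a finite group.

\begin{lemma}\label{L:gen}
A finite $\Z[G]$-module $M$ is generated by $s$ elements if and only if $\dim\Hom_G(M,V)\leq s\dim V$ for every prime $\ell$ and every simple $\F_\ell[G]$-module $V$.
\end{lemma}

\begin{proof}
By Nakayama's lemma and the Chinese remainder theorem, we may assume that $M$ is a semisimple $\F_\ell[G]$-module. The inequality then says that the multiplicity of $V$ in $M$ is at most its multiplicity in the largest semisimple quotient of $\F_\ell[G]^s$.
\end{proof}

If $1\to N\to\Pi\to G\to1$ is exact and $V$ is a $G$-module, we have the exact sequence
\begin{equation}\label{E:five}
0\to H^1(G,V)\to H^1(\Pi,V)\to\Hom_G(N^{\ab},V)\to H^2(G,V)\to H^2(\Pi,V).
\end{equation}

\begin{lemma}\label{L:rel}
Let $F$ be a free group of rank $d$, and let $R$ be the kernel of a surjection $F\to G$. Suppose that $\delta(G)\leq u$. Then $R^{\ab}/h$ is generated by $d+u$ elements as a $G$-module for every $h\geq1$. Moreover, $\chi(G,M)\leq(u+1)\dim M$ for every finite $\F_\ell[G]$-module $M$, simple or not.
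\end{lemma}

\begin{proof}
We have $H^2(F,M)=0$ and $h^1(F,M)=(d-1)\dim M+h^0(G,M)$. Thus \eqref{E:five} gives
\[
\dim\Hom_G(R^{\ab},M)=(d-1)\dim M+\chi(G,M).
\]
For simple $M$ this is at most $(d+u)\dim M$, so the first claim follows from Lemma~\ref{L:gen}. The first claim in turn bounds the left side by $(d+u)\dim M$ for every $M$.
\end{proof}

We will also use Fox derivatives \cite{Fox}. If $z_1,\dots,z_d$ is a basis of $F$, then $r\mapsto(\partial r/\partial z_j)_j$ gives an injection of left $G$-modules
\begin{equation}\label{E:fox}
R^{\ab}/\ell\hookrightarrow\F_\ell[G]^d.
\end{equation}
This is the inclusion of the $1$-cycles in the $1$-chains of the Cayley graph. Let $\phi$ be an automorphism of $F$ that commutes with the map to $G$. By the chain rule, its action on $R^{\ab}/\ell$ is the restriction of right multiplication by the Jacobian matrix $(\partial\phi(z_i)/\partial z_j)_{i,j}$, evaluated in $\F_\ell[G]$.

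\begin{lemma}[Gasch\"utz \cite{Gas}]\label{L:gas}
Let $G$ be solvable and $d\geq1$. If $h^1(G,V)\leq(d-1)\dim V$ for every prime $\ell$ and every simple $\F_\ell[G]$-module $V$, then $G$ is generated by $d$ elements.
\end{lemma}

\begin{proof}
The hypothesis passes to quotients, so we induct on $|G|$. Let $V$ be a minimal normal subgroup, which is a simple module, and fix $d$ generators of $G/V$. Each of the $|V|^d$ lifts of this tuple generates either $G$ or a complement of $V$, and each complement contains exactly one lift. If complements exist, their number is the number $|Z^1(G/V,V)|$ of cocycles. In that case there is also a cocycle on $G$ that is the identity on $V$, so
\[
|Z^1(G/V,V)|<|Z^1(G,V)|\leq|V|\,|H^1(G,V)|\leq|V|^d.
\]
Hence some lift generates $G$.
\end{proof}

\section{Bounding the number of generators}\label{S:GS}

In this section we prove Proposition~\ref{P:GS}. If $H^1(G,V)$ is large, we will stack tensor powers of $V$ into arbitrarily long nonsplit extensions, which a finite group cannot support.

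\begin{lemma}\label{L:rho}
Let $G$ be a finite solvable group with $\delta(G)\leq u$, and let $\ell$ be a prime. Let $\rho$ be the largest value of $h^1(G,V)/\dim V$ over simple $\F_\ell[G]$-modules $V$. Then $\rho<3+2\sqrt{u+3}$.
\end{lemma}

\begin{proof}
Put $s=\rho+u+1$. Induction on length gives $h^1(G,M)\leq\rho\dim M$ for every finite $\F_\ell[G]$-module $M$. So Lemma~\ref{L:rel} gives
\begin{equation}\label{E:h2}
h^2(G,M)\leq s\dim M.
\end{equation}
Suppose that $\rho\geq3+2\sqrt{u+3}$. Then $(\rho-3)^2\geq4u+12$, which rearranges to $(\rho-1)^2\geq4s$. Hence $\rho\geq1+2\sqrt s$.

Let $V$ attain the maximum, let $n=\dim V$, and let $C$ be the kernel of the action of $G$ on $V$. We claim that restriction
\begin{equation}\label{E:res}
H^1(G,V)\to\Hom(C,V)
\end{equation}
is injective, that is, $H^1(G/C,V)=0$. This is clear if $G=C$. Otherwise a minimal normal subgroup of $G/C$ is elementary abelian, and it has no nonzero fixed vector because $V$ is faithful and simple. Its order is therefore prime to $\ell$, and the claim follows by inflation and restriction.

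We now construct vector spaces $B_k$, with trivial action, and extensions of $G$-modules
\begin{equation}\label{E:Mk}
0\to V\otimes M_{k-1}\to M_k\to B_k\to0.
\end{equation}
Start with $M_{-1}=0$ and $M_0=B_0=\F_\ell$. Tensoring \eqref{E:Mk} with $V$ gives an exact sequence
\[
H^1(G,V\otimes M_k)\to H^1(G,V)\otimes B_k\to H^2(G,V\otimes V\otimes M_{k-1}).
\]
Let $B_{k+1}$ be a subspace of the first term that maps isomorphically onto the kernel of the second map. The inclusion of $B_{k+1}$ in $H^1(G,V\otimes M_k)$ defines the next extension $M_{k+1}$.

Write $\beta_k=n^{-k}\dim B_k$, so that $\dim M_k=n^k(\beta_0+\dots+\beta_k)$. By \eqref{E:h2},
\[
\beta_{k+1}\geq\rho\beta_k-s(\beta_0+\dots+\beta_{k-1}).
\]
It follows by induction that $\beta_{k+1}\geq(1+\sqrt s)\beta_k$. Indeed, the earlier cases give $\beta_0+\dots+\beta_{k-1}\leq\beta_k/\sqrt s$, and then $\beta_{k+1}\geq(\rho-\sqrt s)\beta_k$. In particular, every $B_k$ is nonzero.

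The module $M_k$ has a filtration with successive quotients $V^{\otimes j}\otimes B_{k-j}$, for $0\leq j\leq k$, and $C$ acts trivially on these. For $c\in C$, the operator $c-1$ maps each quotient to the next by $1\otimes\theta_{k-j}(c)$. Here $\theta_i(c)\colon B_i\to V\otimes B_{i-1}$ is obtained by evaluating at $c$ the composite
\[
B_i\hookrightarrow H^1(G,V)\otimes B_{i-1}\hookrightarrow\Hom(C,V)\otimes B_{i-1}.
\]
This composite is injective by \eqref{E:res}. So for $j<k$, no nonzero element of $V^{\otimes j}\otimes B_{k-j}$ is killed by all of the maps $1\otimes\theta_{k-j}(c)$. Starting from a nonzero element of $B_k$, we find $c_1,\dots,c_k\in C$ such that $(c_1-1)\cdots(c_k-1)$ is nonzero on $M_k$.

However, $C$ acts on $M_k$ through an $\ell$-group $P$ of order at most $|G|$. The augmentation ideal of $\F_\ell[P]$ is nilpotent, so its $|P|$th power is zero. Taking $k=|G|$ gives a contradiction.
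\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:GS}]
Let $\rho$ be the largest of the numbers in Lemma~\ref{L:rho} as $\ell$ varies; they vanish for $\ell\nmid|G|$. By Lemma~\ref{L:gas}, the group $G$ is generated by $\lceil\rho\rceil+1<\rho+2<5+2\sqrt{u+3}$ elements.
\end{proof}

\section{Construction of curves}\label{S:curves}

The next result places no restriction on the order of the finite group $E$.

\begin{proposition}\label{P:curve}
Let $F$ be a free group of rank $g\geq2$, let $\phi\in\Aut(F)$, and let $E$ be the quotient of $F$ by a $\phi$-stable normal subgroup of finite index. Fix a prime $p$. For every sufficiently large power $q$ of $p$, there are a curve $X$ of genus $g$ over $\F_q$ and a surjection
\[
\pi_1(X)\to E\rtimes_\phi\widehat\Z
\]
compatible with the projections to $\Gal(\overline\F_q/\F_q)=\widehat\Z$.
\end{proposition}

Let $\mathcal H$ be the stack over $\F_p$ of stable one-pointed curves $(X,x)$ of genus $g$, together with an $E$-torsor over $X$ and a point of the torsor above $x$. It is algebraic and locally of finite type \cite{Ols}. Such pointed torsors have no automorphisms over $X$, and they extend uniquely over nilpotent thickenings. Thus $\mathcal H\to\overline{\mathcal M}_{g,1}$ is representable and \'etale. In particular $\mathcal H$ is smooth, so its connected components are irreducible. The group $\Aut(E)$ acts on $\mathcal H$ by pushing out torsors.

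A tuple $\mathbf e=(e_1,\dots,e_g)\in E^g$ defines a morphism
\[
\kappa_{\mathbf e}\colon\overline{\mathcal M}_{0,2g+1}\to\mathcal H
\]
as follows. Given a stable curve $C$ of genus $0$ with marked points $x,a_1,b_1,\dots,a_g,b_g$, glue $a_i$ to $b_i$. In the trivial torsor $C\times E$, glue $(a_i,h)$ to $(b_i,he_i)$ for all $h\in E$, and mark $(x,1)$. The source of $\kappa_{\mathbf e}$ is geometrically connected. So its image lies in a single component $\mathcal H_{\mathbf e}$, and this component is geometrically irreducible.

\begin{lemma}\label{L:nielsen}
If $\mathbf e$ and $\mathbf e'$ are the images in $E$ of two bases of $F$, then $\mathcal H_{\mathbf e}=\mathcal H_{\mathbf e'}$.
\end{lemma}

\begin{proof}
By Nielsen's theorem it suffices to treat permutations of the entries, inversion of an entry, and the move $e_1\mapsto e_2e_1$. The first two amount to relabeling the marked points.

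For the third, take $C=C_0\cup C_1$ with a single node, where $C_1$ carries $a_1,b_2$ and $C_0$ carries the other marked points. Let $X$ be the glued curve, with its torsor. We can obtain $X$ from a second stable curve $C'$ of genus $0$: join $C_0$ to $C_1$ along $a_2=b_2$, and separate the original node of $C$ into marked points $a_2'\in C_1$ and $b_2'\in C_0$.

Trivialize the torsor over $C'$, keeping the old trivialization over $C_0$. Over $C_1$, the new sheet $h$ is then the old sheet $he_2$. In the new trivialization, $(a_1,h)$ is glued to $(b_1,he_2e_1)$, and $(a_2',h)$ is glued to $(b_2',he_2)$. The other gluings are unchanged. Hence $\kappa_{\mathbf e}(C)\simeq\kappa_{(e_2e_1,e_2,\dots,e_g)}(C')$, and the two components meet.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:curve}]
Let $\mathbf e$ be the image of a basis of $F$. The automorphism of $E$ induced by $\phi$ carries $\mathcal H_{\mathbf e}$ to $\mathcal H_{\phi(\mathbf e)}$, and this is $\mathcal H_{\mathbf e}$ by Lemma~\ref{L:nielsen}. The torsors in the image of $\kappa_{\mathbf e}$ are connected, because $\mathbf e$ generates $E$. The number of geometric components is locally constant in a proper flat family with geometrically reduced fibers. So every torsor in $\mathcal H_{\mathbf e}$ is geometrically connected.

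Since $\mathcal H_{\mathbf e}$ is \'etale over $\overline{\mathcal M}_{g,1}$, it has a nonempty affine open subscheme over which $(X,x)$ is smooth and has no automorphisms. Intersect the finitely many translates of this subscheme under the powers of $\phi$. We obtain a geometrically irreducible quasi-projective variety $W$ over $\F_p$, on which $\phi$ acts with finite order. A point of $W(\overline\F_p)$ is a smooth pointed curve $(\overline X,x)$ with a surjection $\psi\colon\pi_1(\overline X,x)\to E$.

The twists of $W_{\F_q}$ by powers of $\phi$ all have the same geometric Betti numbers. By the Lang--Weil estimate, each of them has a rational point once $q$ is large. For such a point, $(\overline X,x)$ descends to a pointed curve over $\F_q$, and the point $x$ gives a splitting $\pi_1(X)=\pi_1(\overline X)\rtimes\overline{\langle\sigma\rangle}$, with $\sigma$ lifting Frobenius. For the appropriate twist we have $\psi(\sigma\gamma\sigma^{-1})=\phi(\psi(\gamma))$ for all $\gamma\in\pi_1(\overline X)$. So $\psi$ extends to the required surjection.
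\end{proof}

\section{Proof of the main theorem}\label{S:main}

\subsection{Proof of (Non-existence)}

Let $X$ be the curve of $K$, let $\Pi=\pi_1(X)$, and let $N$ be the kernel of $\Pi\to G$. Let $V$ be a simple $\F_\ell[G]$-module. Since $L$ has class number one, $N^{\ab}$ is topologically generated as a $G$-module by $u+1$ Frobenius elements, one above each place of $S$. Thus
\[
\dim\Hom_G(N^{\ab},V)\leq(u+1)\dim V.
\]
The map $H^i(\Pi,V)\to H^i(X,V)$ is bijective for $i\leq1$ and injective for $i=2$. The groups $H^i(\overline X,V)$ are finite and vanish for $i>2$. So the Hochschild--Serre spectral sequence over $\F_q$ gives $\sum_{i=0}^3(-1)^i\dim H^i(X,V)=0$. With \eqref{E:five}, we obtain
\[
\chi(G,V)\leq(u+1)\dim V+\dim H^3(X,V).
\]
If $\ell$ is the characteristic, then $H^2(\overline X,V)=0$, so $H^3(X,V)=0$. Otherwise $H^3(X,V)$ is dual to $\Hom_\Pi(V,\mu_\ell)$, which has dimension at most $1$. This proves $\delta(G)\leq u+1$.

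Now suppose that $(K,S)$ is clean for $G$. If $\ell$ divides $|G|$, then $L$ contains no primitive $\ell$th root of unity, so $H^3(X,V)=0$. If $\ell$ does not divide $|G|$, then $\chi(G,V)=h^0(G,V)\leq\dim V$. Hence $\delta(G)\leq u$.\qed

\subsection{Proof of (Existence)}

We keep the hypotheses of (Existence). Let $F_0$ be free on $x_1,\dots,x_d$, and fix a surjection $F_0\to G$ with kernel $R_0$. Let $e$ be the product of the primes dividing $|G|$. We first choose relations adapted to $q$.

\begin{lemma}\label{L:adapt}
There are $r_1,\dots,r_{d+u}\in R_0$, depending on $q$ only through $q\bmod e$, that generate $R_0^{\ab}/e$ as a $G$-module and have the following property. For each prime $\ell\mid e$ with $\ell\neq p$, the matrix
\[
D-\frac{(q-1)^2}{q}I,\qquad\text{where }D=\left(\frac{\partial r_i}{\partial x_j}\right)_{1\leq i,j\leq d},
\]
is invertible over $\F_\ell[G]$.
\end{lemma}

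\begin{proof}
Lemma~\ref{L:rel} provides $d+u$ generators. We may replace the first $d$ of them by their transform under any $U\in\GL_d((\Z/e)[G])$, and this replaces $D$ by $UD$. We can choose $U$ one prime at a time.

Let $\ell\mid e$ with $\ell\neq p$. Since $q\not\equiv0,1\pmod\ell$, the prime $\ell$ is odd and $c=(q-1)^2/q$ is nonzero in $\F_\ell$. Modulo its radical, the ring $M_d(\F_\ell[G])$ is a product of matrix algebras over fields. There, every element is a unit times an idempotent. Units lift modulo the radical, so we can choose $U$ with $UD\equiv-c\epsilon$ for an idempotent $\epsilon$. Then $UD-cI\equiv-c(1+\epsilon)$, which is invertible because $\ell$ is odd.
\end{proof}

Let $g=2d$, and let $F$ be free on $x_1,\dots,x_d,y_1,\dots,y_d$. Extend $F_0\to G$ to $F$ by sending each $y_i$ to $1$, and call the kernel $R$. Define
\[
\phi(x_i)=r_iy_ix_i,\qquad\phi(y_i)=r_iy_i\qquad(1\leq i\leq d).
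\]
This is an automorphism of $F$, since it is the substitution $x_i\mapsto y_ix_i$ followed by the substitution $y_i\mapsto r_iy_i$. It commutes with the map to $G$.

\begin{lemma}\label{L:eigen}
If $\ell\mid e$ and $\ell\neq p$, then neither $q$ nor $q^{-1}$ is an eigenvalue of $\phi$ on $R^{\ab}/\ell$.
\end{lemma}

\begin{proof}
Over $\F_\ell[G]$, the Jacobian of $\phi$ is
\[
J=\begin{pmatrix}I+D&I\\ D&I\end{pmatrix}.
\]
Let $\lambda=q^{\pm1}$, so that $\lambda\neq0,1$ in $\F_\ell$. The Schur complement of the lower right block of $J-\lambda$ is
\[
(1-\lambda)I+D-\frac{D}{1-\lambda}
=\frac{\lambda}{\lambda-1}\left(D-\frac{(\lambda-1)^2}{\lambda}I\right).
\]
For both choices of $\lambda$ we have $(\lambda-1)^2/\lambda=(q-1)^2/q$. So $J-\lambda$ is invertible by Lemma~\ref{L:adapt}, and we conclude by \eqref{E:fox}.
\end{proof}

Let $R_1$ be the intersection of the kernels of all homomorphisms from $R$ to groups of order at most $e^3$. It is characteristic of finite index in $R$. Hence it is normal in $F$ and stable under $\phi$. Put $E=F/R_1$. Only finitely many automorphisms $\phi$ arise as $q$ varies. So for all large $q$, Proposition~\ref{P:curve} gives a curve $X$ over $\F_q$ and surjections
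\[
\Pi=\pi_1(X)\to E\rtimes_\phi\widehat\Z\to G,
\]
where the second map kills the generator $t$ of $\widehat\Z$. Let $Y\to X$ be the resulting $G$-cover, and let $N=\pi_1(Y)$. Since $\pi_1(\overline X)$ maps onto $E$, the cover $Y$ is geometrically connected, and $\pi_1(\overline Y)$ maps onto $R/R_1$. Let $K$ and $L$ be the function fields of $X$ and $Y$.

\begin{lemma}\label{L:factor}
If $\ell\mid e$, then every homomorphism $N\to\F_\ell$ factors through $(R/R_1)\rtimes\widehat\Z$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Hom(R,\F_\ell)=\Hom(R/R_1,\F_\ell)$, viewed as a subspace of $H^1(\overline Y,\F_\ell)$. It is stable under Frobenius, which acts on it through $\phi$. The restriction to $\pi_1(\overline Y)$ of a homomorphism $N\to\F_\ell$ is fixed by Frobenius. So it suffices to show that Frobenius has no nonzero fixed vector on $H^1(\overline Y,\F_\ell)/\Lambda$.

By Schreier's formula, $\dim\Lambda=1+|G|(g-1)$. By the Riemann--Hurwitz formula, this is the genus of $Y$. If $\ell=p$, then the dimension of $H^1(\overline Y,\F_p)$ is at most the genus, so the quotient is zero.

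Suppose that $\ell\neq p$. Since $R$ is free, any pair $(a,b)\colon R\to\F_\ell^2$ lifts to the Heisenberg group of order $\ell^3$, and the lift factors through $R/R_1$. Therefore $a\cup b=0$ in $H^2(R/R_1,\F_\ell)$, and so also in $H^2(\overline Y,\F_\ell)$. Thus $\Lambda$ is Lagrangian, and the cup product identifies $H^1(\overline Y,\F_\ell)/\Lambda$ with $\Lambda^\vee(-1)$. A nonzero fixed vector there would make $q$ or $q^{-1}$ an eigenvalue of $\phi$ on $R^{\ab}/\ell$, contrary to Lemma~\ref{L:eigen}.
\end{proof}

We can now treat all primes together.

\begin{proposition}\label{P:pic}
For every $h\geq1$, the $G$-module $\Pic(Y)/h$ is generated by $u+1$ elements.
\end{proposition}

\begin{proof}
By class field theory, $\Pic(Y)/h\simeq N^{\ab}/h$. By Lemma~\ref{L:gen}, we must show that $\dim\Hom_G(N^{\ab},V)\leq(u+1)\dim V$ for every prime $\ell$ and every simple $\F_\ell[G]$-module $V$.

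If $\ell\nmid e$, then \eqref{E:five} gives $\Hom_G(N^{\ab},V)\simeq H^1(\Pi,V)$. The group $\Pi$ is topologically generated by $2g+1=4d+1\leq u+1$ elements, which gives the bound.

If $\ell\mid e$, then by Lemma~\ref{L:factor} each $f\in\Hom_G(N^{\ab},V)$ is a homomorphism on $(R/R_1)\rtimes\widehat\Z$. By equivariance, its kernel is normal in $E\rtimes\widehat\Z$. We claim that $f$ is determined by its $u+1$ values at $t,r_{d+1},\dots,r_{d+u}$.

Suppose that these values vanish. The kernel of $f$ contains the normal closure of $t$. So it contains
\[
\phi(y_i)y_i^{-1}=r_i\qquad\text{and}\qquad\phi(x_i)x_i^{-1}=r_iy_i\qquad(1\leq i\leq d).
\]
Hence it contains the normal closure of the $y_i$, and the restriction of $f$ to $R$ factors through $R_0^{\ab}/\ell$. It vanishes on the generators $r_1,\dots,r_{d+u}$ of that module. Thus $f=0$, which proves the claim and the bound.
\end{proof}

It remains to choose $S$. The places of $L$ that lie over places of $K$ split completely in $L$ have Dirichlet density one. In each use of the Chebotarev density theorem below we choose such a place, lying over a place of $K$ not used before.

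Let $h=|\Pic^0(Y)|$, and let $m_0,\dots,m_u$ generate $\Pic(Y)/h$ as a $G$-module. Since $N$ is finitely generated, $L$ has finitely many unramified Galois extensions of degree at most $n$ with non-abelian simple group. The Galois group of their compositum is the product of these simple groups, so the compositum is linearly disjoint from every abelian extension. We can therefore choose a place $P_0$ of $L$, with class $m_0$ in $\Pic(Y)/h$, that splits completely in none of these extensions.

Let $Q$ be the quotient of $\Pic(Y)$ by the $G$-submodule generated by $P_0$. It is finite. If $\ell\mid h$, then $Q/\ell$ is generated by $m_1,\dots,m_u$. If $\ell\nmid h$, then $Q/\ell$ is a quotient of $\Pic(Y)/\ell\simeq\Z/\ell$. Since $u\geq1$, the module $Q$ is generated by $u$ elements. Choose places $P_1,\dots,P_u$ representing them, and let $S$ be the set of places of $K$ below $P_0,\dots,P_u$.

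The places above $S$ generate $\Pic(Y)$, so $L$ has class number one. The degree map $\Pic(Y)\to\Z$ is surjective, so the degrees of the places of $S$ have greatest common divisor $1$, and $(K,S)$ is clean for $G$. Finally, a nontrivial unramified Galois extension of $L$ of degree at most $n$, split completely above $S$, would contain one with simple Galois group. The abelian case is excluded by the class number, and the non-abelian case by the choice of $P_0$. This completes the proof of Theorem~\ref{T:general}.\qed

\subsection{Proof of Theorem~\ref{T:main}}

For solvable $G$, we have $T(K,S)\simeq G$ if and only if $K$ has an unramified $G$-extension, split completely at $S$, of class number one. So (1) implies (2) by (Non-existence).

Assume (2). By Proposition~\ref{P:GS}, the group $G$ is generated by $d$ elements for some integer $1\leq d<5+2\sqrt{u+3}$. For $100\leq u\leq103$ this gives $d\leq25$. For $u\geq104$ we have $5+2\sqrt{u+3}\leq u/4$. In both cases $4d\leq u$, and (Existence) with $p=2$ gives (1).

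To compare (2) and (3), we use the formula for $\mu_u$ in \cite[Section 6.2]{SW}. Let $\mathcal L$ be a level of solvable groups containing $G$, that is, the closure of a finite set of finite solvable groups under quotients and subdirect products. The probability that the maximal quotient in $\mathcal L$ of a $\mu_u$-random group is isomorphic to $G$ equals
\[
\frac{1}{|\Aut(G)|\,|G|^u}\prod_V\prod_{j\geq1}\left(1-\frac{|H^0(G,V)|\,|W_V|}{|H^1(G,V)|\,|V|^{u+1}}\,q_V^{-j}\right).
\]
Here $V$ runs over the simple modules with $V\rtimes G\in\mathcal L$, the subspace $W_V\subset H^2(G,V)$ consists of the extensions lying in $\mathcal L$, and $q_V$ is the order of the endomorphism field of $V$. As $\mathcal L$ exhausts the solvable groups, these events decrease to the event in (3). Its probability is therefore
\begin{equation}\label{E:mass}
\frac{1}{|\Aut(G)|\,|G|^u}\prod_\ell\prod_V\prod_{j\geq1}\left(1-\ell^{\chi(G,V)-(u+1)\dim V}q_V^{-j}\right),
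\end{equation}
where $V$ now runs over all simple $\F_\ell[G]$-modules.

The number $\ell^{\chi(G,V)-(u+1)\dim V}$ is an integer power of $q_V$. So the product over $j$ is zero if $\chi(G,V)>(u+1)\dim V$, and it is positive otherwise. For $\ell\nmid|G|$ there are at most $|G|$ modules $V$, and each contributes $1+O(\ell^{-u-1})$. Hence \eqref{E:mass} is positive exactly when $\delta(G)\leq u$.\qed

\section{Examples and applications}\label{S:examples}

\begin{proof}[Proof of Corollary~\ref{C:length}]
Let $I\subset\SL_2(\Z_5)$ be the group of matrices that are upper unitriangular modulo $5$. It is a torsion-free $5$-adic analytic pro-$5$ group of dimension $3$, minimally generated by two elements. By the theorems of Lazard \cite{Laz} and Serre \cite{Ser} it satisfies Poincar\'e duality in dimension $3$, so $h^2(I,\F_5)=h^1(I,\F_5)=2$.

Let $G_k$ be the image of $I$ modulo $5^k$. The kernel of $I\to G_k$ is generated by three elements, so \eqref{E:five} gives $h^2(G_k,\F_5)-h^1(G_k,\F_5)\leq3$. The only simple $\F_5[G_k]$-module is trivial, and hence $\delta(G_k)\leq3$.

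The group $G_1$ has derived length $1$. The kernel of $G_{k+1}\to G_k$ is abelian, so the derived length grows by at most $1$ at each step. It is unbounded because $I$ is not solvable. Thus some $G_k$ has derived length $n$, and we apply (Existence) with $d=2$ and $u=8$.
\end{proof}

The next statement determines the least possible unit rank for every finite solvable group, apart from a bounded range.

\begin{corollary}
For a finite solvable group $G$, let $u(G)$ be the least unit rank of a pair $(K,S)$ that is clean for $G$ and has $T(K,S)\simeq G$. Then
\[
\delta(G)\leq u(G)\leq\max(\delta(G),100).
\]
\end{corollary}

\begin{proof}
Combine (Non-existence) with Theorem~\ref{T:main}.
\end{proof}

\begin{example}
Let $G$ be abelian of rank $r$. Nontrivial simple modules have no cohomology, and the trivial modules give $\delta(G)=\binom r2$. So for $u\geq100$, the group $G$ is the class group of a clean pair of unit rank $u$ whose Hilbert class field has class number one if and only if $\binom r2\leq u$.
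\end{example}

\begin{example}
Let $m\geq3$ divide $\ell-1$, and let $G=\F_\ell^r\rtimes\Z/m$ with $r\geq2$, where $\Z/m$ acts by a faithful scalar character $\eta$. The module $V=\eta^2$ has $h^0=h^1=0$ and $h^2=\binom r2$, and every other simple module has $\chi(G,V)\leq\dim V$. So $\delta(G)=\binom r2-1$. For $u\geq100$, this group is the Galois group of the tower of a clean pair of unit rank $u$ exactly when $\binom r2\leq u+1$. Its abelianization is cyclic, so the obstruction is invisible in the maximal quotients of $G$ of prime power order.
\end{example}

\end{document}
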